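\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\e{\mathrm{e}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
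\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\title{Class groups of real quadratic orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite cyclic group is the class group of a real quadratic order, and that every finite abelian group is the principal genus of such an order.
We also prove the infinitude part of Artin's conjecture for fundamental units modulo inert primes.
It follows that $\Q(\sqrt2)$ contains infinitely many half-factorial orders, as conjectured by Coykendall.
The proofs use the recent zero-free half-plane for Dedekind zeta functions and do not assume the generalized Riemann hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a real quadratic field with discriminant $d_K$, maximal order $\cO$ and fundamental unit $\eps$.
The orders in $K$ are the rings $R_f=\Z+f\cO$ with $f\ge1$.
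The \emph{class group} $\Pic(R_f)$ consists of the invertible fractional $R_f$-ideals modulo the principal ones.
If we only divide by principal ideals with a generator of positive norm, we obtain Gauss's group of classes of primitive binary quadratic forms of discriminant $f^2d_K$.
The squares in this group form the \emph{principal genus}.
The quotient by the principal genus is an elementary $2$-group, which is described by genus theory.

The \emph{inverse class group problem} asks which finite abelian groups are class groups.
All of them occur for Dedekind domains \cite{Cla66}, and even for rings of $S$-integers \cite{Per99}.
All of them are subgroups of class groups of real cyclotomic fields \cite{MSW21}.
On the other hand, some do not occur for imaginary quadratic fields; see \cite{HJK19}.
It is not known whether every positive integer is the class number of a real quadratic field.
We consider the problem in Gauss's setting, where the discriminant need not be fundamental.

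For a prime $\ell\nmid 2d_K$, the ratio $|\Pic(R_\ell)|/|\Pic(\cO)|$ is the index of the subgroup generated by $\eps$ in the cyclic group $(\cO/\ell\cO)^\times/\F_\ell^\times$.
So the problem is tied to Artin's conjecture on primitive roots.
Under the generalized Riemann hypothesis (GRH), such indices can be studied with Hooley's method \cite{Hoo67}; see \cite{Len77} and \cite{Che02}.
Without GRH, the infinitude part of Artin's conjecture was recently proved for rational integers in \cite{OAI26c}.
That paper constructs primes $\ell$ with control on the factors of $\ell-1$.
It does not treat inert primes, where the group has order $\ell+1$, or indices larger than $1$.

Our main result collects Corollary~\ref{cor:cyclic} and Theorems~\ref{thm:inert} and~\ref{thm:genus}.

\begin{mainthm}\
\begin{enumerate}[(i)]
\item\label{main:cyclic} Every finite cyclic group is the class group of infinitely many real quadratic orders. In particular, every positive integer is the class number of such an order.
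\item\label{main:genus} There is a real quadratic field $K$ such that every finite abelian group is isomorphic to the principal genus of infinitely many orders in $K$.
\item\label{main:inert} A real quadratic field has infinitely many inert primes $\ell$ with $\Pic(R_\ell)\simeq\Pic(\cO)$ if and only if its fundamental unit has norm $-1$.
\end{enumerate}
\end{mainthm}

Part~\ref{main:inert} has two applications.
Coykendall \cite{Coy01} conjectured that there are infinitely many half-factorial real quadratic orders, and that this is already so in $\Q(\sqrt2)$.
Pollack \cite{Pol24} proved the first statement, and obtained the second under GRH.
We remove this hypothesis and determine all real quadratic fields with infinitely many half-factorial orders.
We also show that there are infinitely many primes $\ell$ modulo which the Fibonacci sequence has the maximal period $2(\ell+1)$.

Apart from classical results, we rely on two inputs.
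The first is the non-vanishing of Dedekind zeta functions for $\Re s>31/32$, which is currently available in preprint form; see Theorem~\ref{thm:zerofree}.
The second, needed only for \ref{main:cyclic} and \ref{main:genus}, is the numerical fact that at least $1025$ real quadratic fields of prime discriminant have class number one.
All but at most $1024$ of these fields satisfy \ref{main:genus}, but the proof does not tell us which.
The orders that we construct are not maximal, and the inverse problem for maximal orders remains open.

The proof uses two sources of primes.
The first combines Hooley's method with the counting argument used by Gupta and Murty \cite{GM84} and Heath-Brown \cite{HB86}.
It prescribes the index exactly, but each condition that we impose may fail in up to $1024$ fields.
Hence it cannot handle groups with arbitrarily many different cyclic factors.
The second source works in every field but controls the index only partly.
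It consists of primes $\ell=ch\pm1$, with $c$ given, such that $h$ has neither very small nor very large prime factors.

To find the latter we follow the strategy of \cite{OAI26b}, which treats smooth values of $\ell-1$ and builds on \cite{Tao16}, \cite{HR21} and \cite{Pil23}.
We take from \cite{OAI26b} the graph whose vertices carry lists of prime divisors, its comparison with an independent model using two blocks of labels, and the reduction of bilinear sums to correlations.
Li and Zhuang \cite{LZ26} observed that the argument carries over to $\ell+1$; see \cite{Wal26} and \cite{TPC26} for further developments.
We need arbitrary $c$, congruence conditions and a loss of only a power of the logarithm, so we give a complete proof.
In it, the analysis of closed walks is replaced by an estimate for the influences of functions of low degree.

The text is organized in the following way.
Section~\ref{sec:prelim} relates class groups to indices of units and states the analytic input.
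In Section~\ref{sec:index}, we prescribe the index and prove part~\ref{main:cyclic}.
Section~\ref{sec:low} contains two lemmas on functions of independent residues.
They are used in Section~\ref{sec:graph} to bound the norm of a signed graph, which gives a correlation estimate in Section~\ref{sec:corr}.
The shifted primes are constructed in Section~\ref{sec:shifted}.
In Section~\ref{sec:genus}, we prove parts~\ref{main:genus} and~\ref{main:inert}.
The applications are in Section~\ref{sec:app}.

\section{Preliminaries and notation}\label{sec:prelim}

Let $K$ be a real quadratic field with quadratic character $\chi_K$ and conjugation $\alpha\mapsto\alpha'$.
For a prime $\ell\nmid2d_K$, put $U_\ell=(\cO/\ell\cO)^\times/\F_\ell^\times$.
Reducing $\alpha/\alpha'$ modulo a prime above $\ell$ identifies $U_\ell$ with $\F_\ell^\times$ if $\ell$ splits, and with the elements of norm one in $\F_{\ell^2}$ if $\ell$ is inert.
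So $U_\ell$ is cyclic of order $\ell-\chi_K(\ell)$.
We define the \emph{index}
\[ i_K(\ell)=[U_\ell:\langle\eps\rangle]. \]

Let $\cF$ be the set of fields $\Q(\sqrt d)$ of class number one with $d\equiv1\pmod4$ prime.
Recall that $\eps$ has norm $-1$ whenever $d_K$ is prime.
We will use that $|\cF|\ge1025$.
Indeed, about three quarters of the roughly $10^5$ primes $d\equiv1\pmod 4$ up to $2776817$ give class number one; see \cite{Kur75}, and \cite{tRW03} for larger computations.

\begin{lemma}\label{lem:pic}
Let $\ell\nmid2d_K$ be a prime and let $f$ be a product of distinct such primes.
\begin{enumerate}[(i)]
\item\label{pic:kernel} The map $\Pic(R_\ell)\to\Pic(\cO)$ is onto, and its kernel is cyclic of order $i_K(\ell)$.
\item\label{pic:odd} The index $i_K(\ell)$ is odd if and only if $\eps$ has norm $-1$ and $\ell\equiv3\pmod4$.
\item\label{pic:genus} If $K\in\cF$, then the principal genus of $R_f$ is isomorphic to $\big(\prod_{\ell\mid f}U_\ell^2\big)/\langle\eps^2\rangle$.
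\end{enumerate}
\end{lemma}
\begin{proof}
The map $\Pic(R_f)\to\Pic(\cO)$ is onto by \cite[Sec.~I.12]{Neu99}.
Each class in its kernel has a representative $I$ with $I\cO=\cO$.
The invertible ideals with this property form a group isomorphic to $U=\prod_{\ell\mid f}U_\ell$, by taking local generators; see \cite[Lem.~6.6]{Mar23}.
Such an ideal can only be generated by a unit of $\cO$.
So the kernel is $U/\langle\eps\rangle$, which gives \ref{pic:kernel}.

If $K\in\cF$, then every fractional $\cO$-ideal has a generator of positive norm, and the units of positive norm are $\pm\eps^{2j}$.
Hence Gauss's group is $U/\langle\eps^2\rangle$, which gives \ref{pic:genus}.
Finally, the Legendre symbol of the norm is the character of order two of $U_\ell$. This proves \ref{pic:odd}.
\end{proof}

The next result extends the quasi-Riemann hypothesis of \cite{OAI26a} to all number fields.
A larger half-plane is obtained in \cite{Liu26}.

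\begin{thm}[{\cite[Thm.~1.1]{CT26}}]\label{thm:zerofree}
The Dedekind zeta function of a number field has no zero with $\Re s>31/32$.
\end{thm}

Considering cyclotomic fields, we see that the same holds for Dirichlet $L$-functions.
The explicit formula and Perron's formula give the following standard consequences, exactly as under GRH; see \cite[Ch.~5]{IK04} and \cite{LO77}.

\begin{lemma}\label{lem:analytic}
For $X\ge2$, the following hold with absolute constants.
\begin{enumerate}[(i)]
\item\label{an:primes} For a Dirichlet character $\chi$ modulo $q$ and real $t$, we have
\[ \sum_{p\le X}\chi(p)p^{-it}\log p=\one_{\chi\text{ principal}}\frac{X^{1-it}}{1-it}+O\big(X^{31/32}\log^2(qX(2+|t|))\big). \]
\item\label{an:mobius} The sum of $\mu(m)$ over the integers $1\le m\le X$ in any residue class, to any modulus, is $O(X^{39/40})$.
\item\label{an:split} The number of primes up to $X$ which split completely in a Galois extension $F/\Q$ of degree $n$ is
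\[ \ll \frac{X}{n\log X}+X^{31/32}\Big(\log X+\frac{\log|d_F|}{n}\Big). \]
\end{enumerate}
\end{lemma}

Note that \ref{an:mobius} is trivial for moduli larger than $X^{1/40}$.

\begin{lemma}\label{lem:kummer}
Let $q\nmid2d_K$ be a prime. The number of primes $\ell\le X$ with $q\mid i_K(\ell)$ is
\[ \ll_K \frac{X}{q^2\log X}+X^{31/32}\log(qX). \]
\end{lemma}
\begin{proof}
Let $\rho$ be a $q$-th root of $\eps/\eps'=\pm\eps^2$ and let $\zeta$ be a primitive $q$-th root of unity.
The field $\Q(\zeta,\rho)$ is Galois of degree $2q(q-1)$.
It has an automorphism $\iota$ which inverts $\zeta$ and $\rho$.
The group $\langle\zeta,\rho\rangle$ is Galois stable, so $\iota$ is central.
Its fixed field $F$ is Galois of degree $n=q(q-1)$ and unramified outside $qd_K$.
Hence $\log|d_F|\ll_K n\log q$ by \cite[Prop.~6]{Ser81}.

Assume that $q\mid i_K(\ell)$ and put $\sigma=\chi_K(\ell)$.
Then $\ell\equiv\sigma\pmod q$ and $\rho^{\ell}\equiv\rho^\sigma$ modulo a prime above $\ell$.
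The $q$-th roots of $(\eps/\eps')^\sigma$ are distinct modulo this prime.
So the Frobenius is $1$ or $\iota$, and $\ell$ splits completely in $F$.
We conclude by Lemma~\ref{lem:analytic}.\ref{an:split}.
\end{proof}

We write $\e(t)=\exp(2\pi it)$, and $y\sim Y$ for $Y\le y<2Y$.
The divisor function is $\tau$, Euler's function is $\varphi$, and Dirichlet convolution is $*$.

\section{Prescribing the index}\label{sec:index}

In this section, we treat many fields at once.
Let $d_1,\ldots,d_s$ be distinct primes congruent to $1$ modulo $4$, with $s=1025$, and let $\eps_j$ be the fundamental unit of $K_j=\Q(\sqrt{d_j})$.

\begin{lemma}\label{lem:indep}
If $u=\prod_j\eps_j^{a_j}$ is an $m$-th power in the maximal abelian extension $\Q^{\mathrm{ab}}$ of $\Q$, then $m$ divides every $a_j$.
\end{lemma}
\begin{proof}
As $\Q^{\mathrm{ab}}$ contains all roots of unity, we can assume by induction that $m$ is prime.
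Let $\iota$ be an automorphism of $\Q^{\mathrm{ab}}$ which moves $\sqrt{d_j}$ and fixes the other square roots.
Then $u/\iota(u)=(-\eps_j^2)^{a_j}$ is an $m$-th power in $\Q^{\mathrm{ab}}$.
If $m$ is odd and $m\nmid a_j$, then the real $m$-th root of $\eps_j$ lies in $\Q^{\mathrm{ab}}$.
This is impossible, since it has non-real conjugates.
If $m=2$, then $\sqrt u$ is real or purely imaginary, and $\iota$ commutes with complex conjugation.
So $u$ and $\iota(u)$ have the same sign, and $a_j$ is even.
\end{proof}

\begin{prop}\label{prop:index}
Let $n$ and $m$ be positive integers, with $m$ odd.
For at least one $j$, there are infinitely many primes $\ell\equiv1\pmod m$ which split in $K_j$ and satisfy $i_{K_j}(\ell)=n$.
\end{prop}
\begin{proof}
Put $a=8mn^2d_1\cdots d_s$.
For $z>a$, let $b$ be the product of the primes $q\le z$ not dividing $a$.
Let $F$ be the Galois extension of $\Q$ generated by a primitive $2ab$-th root of unity $\zeta$ and the real roots $\eps_j^{1/ab}$.
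By Lemma~\ref{lem:indep}, it has degree $\varphi(2ab)(ab)^s$.
So, for each unit $u$ modulo $2ab$ with $u\equiv1\pmod{d_1\cdots d_s}$ and all $c_j\in\Z/ab\Z$, there is an automorphism
\[ \zeta\longmapsto\zeta^u,\qquad \eps_j^{1/ab}\longmapsto\zeta^{2c_j}\eps_j^{1/ab}. \]
We select those which satisfy the following conditions.
\begin{itemize}
\item If $n$ is even, then $u\equiv1\pmod{2a}$ and $c_j\equiv n/2\pmod a$ for all $j$.
\item If $n$ is odd, then $u$ is $1$ modulo the odd part of $2a$ and $-1$ modulo its $2$-part, and $c_j\equiv n\pmod a$ for all $j$.
\item For each prime $q\mid b$, either $u\not\equiv1\pmod q$ or $q$ divides no $c_j$.
\end{itemize}
Their proportion is $\varphi(2a)^{-1}a^{-s}\prod_{q\mid b}(1-\delta_q)$, where $\delta_q\le\min(1/2,s/(q^2-q))$.
This is at least some $\delta>0$ independent of $z$.
By Chebotarev's theorem, the primes $\ell$ with a selected Frobenius have density at least $\delta$.

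Such a prime is $1$ modulo $m$ and splits in all $K_j$.
Modulo the corresponding prime of $F$, write $\eps_j\equiv g^{e_j}$, where $g$ generates $\F_\ell^\times$.
Then
\[ i_{K_j}(\ell)=\gcd\big(\ell-1,\ (\ell-1)/2+2e_j\big). \]
If $t$ divides both $ab$ and $\ell-1$, then $\eps_j^{(\ell-1)/t}\equiv\zeta^{2abc_j/t}$, so $\gcd(t,e_j)=\gcd(t,c_j)$.
It follows that $i_{K_j}(\ell)$ and $n$ have the same valuation at every odd prime $q\le z$.
This also holds at $2$.
For odd $n$, use that $\ell\equiv3\pmod4$.
For even $n$, use that $2e_j$ has the same $2$-adic valuation as $n$, while $(\ell-1)/2$ has a larger one.

It remains to exclude the primes $q>z$.
By Lemma~\ref{lem:kummer}, the number of $\ell\le X$ for which some index has a prime factor in $(z,X^{1/33}]$ is
\[ \ll \frac{X}{z\log X}+X^{1/33+31/32}\log X. \]
We fix $z$ so large that this is less than $\delta X/(2\log X)$ for large $X$.

Now assume that a prime $q>X^{1/33}$ divides $33$ of the indices of $\ell\le X$.
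The corresponding $33$ units generate a subgroup of $\F_\ell^\times$ of order less than $X^{32/33}$.
By the pigeonhole principle, some non-trivial product $v$ of these units, with exponents of absolute value at most $Y=X^{32/1089}$, reduces to $1$.
There are $O(Y^{33})$ such products.
The norm of $v-1$ is a non-zero integer with $O(Y)$ prime factors.
So this happens for $O(Y^{34})=O(X^{1088/1089})$ primes $\ell$.

We are left with $\gg X/\log X$ primes.
For each of them, $\ell-1$ has at most $32$ prime factors larger than $X^{1/33}$, and each such factor divides at most $32$ indices.
As $s>32^2$, one of the indices equals $n$.
\end{proof}

\begin{cor}\label{cor:cyclic}
Let $n\ge1$. All but at most $1024$ fields in $\cF$ contain infinitely many orders with class group $\Z/n\Z$.
\end{cor}
\begin{proof}
Combine Proposition~\ref{prop:index} with Lemma~\ref{lem:pic}.\ref{pic:kernel}.
\end{proof}

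\begin{cor}\label{cor:anchor}
All but at most $1024$ fields $K\in\cF$ have the following property: for every odd $m$, there is a split prime $\ell\equiv1\pmod m$ with $i_K(\ell)=1$.
\end{cor}
\begin{proof}
If $1025$ fields fail, say for $m_1,\ldots,m_s$, apply Proposition~\ref{prop:index} with $n=1$ and $m=m_1\cdots m_s$.
\end{proof}

\section{Functions of low degree}\label{sec:low}

From here to the end of Section~\ref{sec:shifted}, the number $x$ is large in terms of all fixed data, on which the implied constants may depend.
Put $L=\log x$ and
\begin{gather*}
T=\lfloor\log L\rfloor,\quad M=\lfloor L^{1/100}\rfloor,\quad N=\lfloor L^{1/5}\rfloor,\quad B=\lfloor L^{1/2}\rfloor,\\
Q=\exp(L^{1/20}),\quad P=\exp(L^{1/10}),\quad H=\lfloor\exp(L^{1/8})\rfloor.
\end{gather*}
We will freely use that
\[ L^{O(M)}=Q^{o(1)},\quad Q=P^{o(1)},\quad P^{O(M)}=H^{o(1)},\quad H=e^{o(N)},\quad H^N=e^{o(B)}. \]
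Let $\cP$ be the set of primes in $(P,P^{1.01}]$ and put $V=\sum_{p\in\cP}1/p$.
Then $1\ll V\le1$.

Give $\Omega=\prod_{p\in\cP}\Z/p\Z$ the uniform probability measure.
For $z\in\Omega$, we say that $p\in\cP$ \emph{hits} the integer $n$ if $z_p\equiv n\pmod p$.
For an integer $n_0$, put $z(n_0)=(-n_0\bmod p)_p$.
In $z(n_0)$, the prime $p$ hits $n$ exactly when $p\mid n_0+n$.

Let $E_p$ be the operator on $L^2(\Omega)$ which averages over $z_p$.
A function has \emph{degree at most $B$} if it is a sum of functions each depending on at most $B$ coordinates.
These functions span the eigenspaces of $\sum_p(1-E_p)$ with eigenvalue at most $B$.
So, if $\phi$ is within distance $\delta$ of such a function, its \emph{influence} satisfies
\begin{equation}\label{eq:inf}
\Inf(\phi):=\sum_p\|\phi-E_p\phi\|^2\le B\|\phi\|^2+|\cP|\delta^2.
\end{equation}
Let $\Pi_{p,n}$ be the orthogonal projection onto the functions $(p\one_{z_p=n}-1)g$ with $g$ independent of $z_p$.
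Then $\Pi_{p,n}\phi=0$ if and only if $\phi|_{z_p=n}=E_p\phi$, and
\begin{equation}\label{eq:proj}
\sum_{n\bmod p}\|\Pi_{p,n}\phi\|^2=\frac p{p-1}\|\phi-E_p\phi\|^2.
\end{equation}
Put $\Inf_n(\phi)=\sum_p\|\Pi_{p,n}\phi\|^2$.
This quantity controls the effect of forcing a few primes to hit $n$.

\begin{lemma}\label{lem:pin}
Let $\phi\in L^2(\Omega)$, $S\subseteq\cP$, $n\in\Z$ and $w\ge1$.
Let $b=(b_1,\ldots,b_w)$ run over the tuples of distinct primes in $\cP\setminus S$.
Write $\phi_b$ for $\phi$ with the coordinates in $b$ set equal to $n$.
Write $\one_b$ for the indicator of the event that at most $T$ primes outside $S\cup b$ hit $n$.
Then
\[ \sum_b\frac{\|\one_b(\phi_b-\phi)\|^2}{b_1\cdots b_w}\le6(T+w)^w\Big(\Inf_n(\phi)+\frac{\Inf(\phi)}P\Big). \]
\end{lemma}
\begin{proof}
Put $\phi^0=\prod_p(1-\Pi_{p,n})\phi$, $\phi^1=\phi-\phi^0$ and $E_b=\prod_jE_{b_j}$.
The projections commute, so $\|\phi^1\|^2\le\Inf_n(\phi)$ and $\phi^0_b=E_b\phi^0$.
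Hence
\[ \phi_b-\phi=\phi^1_b-E_b\phi^1+(E_b\phi-\phi). \]
The quantity $\|\one_b\phi^1_b\|^2/(b_1\cdots b_w)$ is the integral of $|\phi^1|^2$ over the event that $\one_b=1$ and all primes in $b$ hit $n$.
Each point of $\Omega$ lies in at most $(T+w)^w$ of these events.
So the first term contributes at most $(T+w)^w\|\phi^1\|^2$.
As $V\le1$, the second contributes at most $\|\phi^1\|^2$.
For the third, we use $\|\phi-E_b\phi\|^2\le\sum_j\|\phi-E_{b_j}\phi\|^2$ and get at most $w\Inf(\phi)/P$.
\end{proof}

\begin{lemma}\label{lem:trunc}
Let $n_1,\ldots,n_m$ be integers, with $m\le2N$.
Let $G$ be a function on $\Omega$ with $|G|\le1$ which depends only on the set $\{(p,j):p\text{ hits }n_j\}$.
\begin{enumerate}[(i)]
\item\label{trunc:deg} $G$ is within distance $e^{-B}$ of a function of degree at most $B$.
\item\label{trunc:int} The mean of $G(z(n_0))$ over any interval of at least $\exp(L^{9/10})$ integers $n_0$ differs from $\E G$ by at most $e^{-B}$.
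\end{enumerate}
\end{lemma}
\begin{proof}
Regard $G$ as a function bounded by $1$ on all subsets of $\cP\times\{1,\ldots,m\}$.
Let $\cZ=\cZ(z)$ be the set of primes which hit some $n_j$.
For $I\subseteq\cZ$, let $G(I)$ be the value obtained by keeping only the hits of the primes in $I$, and put $g(I)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}G(I')$.
Then $G=\sum_{I\subseteq\cZ}g(I)$.
The part $G_B$ of this sum with $|I|\le B$ has degree at most $B$, and it equals $G$ when $|\cZ|\le B$.
For $|\cZ|>B\ge j$ we have $\binom{|\cZ|}{j}\le\binom{|\cZ|}{B+1}\binom{B+1}j$.
As $|g(I)|\le2^{|I|}$, this gives
\[ |G-G_B|\le G^*:=3^{B+1}\binom{|\cZ|}{B+1}. \]
The primes lie in $\cZ$ independently, with probabilities adding up to at most $2N$.
Sorting pairs of subsets by the size of their union, we find
\[ \E(G^*)^2\le9^{B+1}\sum_{j>B}\frac{(6N)^j}{j!}\le e^{-4B}. \]
This proves \ref{trunc:deg}.
Both $G_B(z(n_0))$ and $G^*(z(n_0))$ are sums of periodic functions of $n_0$ whose number, sizes and periods are at most $P^{O(B)}=\exp(O(L^{3/5}))$.
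So their means over the interval are within $e^{-2B}$ of their expectations, and \ref{trunc:int} follows.
\end{proof}

\section{A graph of dilations}\label{sec:graph}

Fix an even integer $r\ge200$, and let $k$ be an integer with $0<|k|\le L^{O(1)}$.
In this section, we encode the shift by $k$ and its dilates in a matrix $\cA$.
We show that $\cA$ is usually close to a matrix $\cC$ which averages over long ranges of shifts.

Let $\Gamma$ be an array of \emph{slots} with $r$ rows and $M$ columns.
Let $\Gamma_1$ consist of the first $r/2$ rows and $\Gamma_2$ of the others.
A \emph{transversal} $\omega$ is a set containing one slot from each row.
A \emph{list} is an element $S\in\cP^\Gamma$, and its entries are its \emph{labels}.
For $W\subseteq\Gamma$, we write $S_W$ for the product of the labels in $W$.
A random list has independent labels, each equal to $p$ with probability $1/(Vp)$.

\begin{df}
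A list is \emph{good} if its labels are distinct and, for each $p\in\cP$ which is not a label, every class modulo $p$ contains $S_\omega$ for at most $2^r$ transversals $\omega$.
\end{df}

\begin{lemma}\label{lem:good}
A random list is good with probability at least $1-Q/P$.
\end{lemma}
\begin{proof}
Two labels coincide with probability $O(M^2/P)$.
Assume that they are distinct and that $S$ is not good.
Then there are a prime $p\in\cP$ which is not a label, and transversals $\omega_0\ne\omega_1$ and $\omega_2\not\subseteq\omega_0\cup\omega_1$, with $S_{\omega_0}\equiv S_{\omega_1}\equiv S_{\omega_2}\pmod p$.
Fix the transversals, and fix all labels except one in $\omega_2\setminus(\omega_0\cup\omega_1)$.
The non-zero integer $S_{\omega_0}-S_{\omega_1}$ leaves at most $2r$ choices for $p$.
Each choice confines the last label to one class modulo $p$, which has probability $O(\log P/P)$.
The total is $O(M^{3r}\log P/P)$.
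\end{proof}

\begin{df}
A \emph{state} is a pair $s=(n,S)\in\Z\times\cP^\Gamma$.
The \emph{move} of type $W\subseteq\Gamma$ with coefficient $\kappa$ is the matrix $\cK$ indexed by states such that
\[ \cK\big((n,S),(n',S')\big)=V^{-|W|}\kappa(t,S,S') \]
if $S$ and $S'$ agree outside $W$ and $n'=n+tS_{\Gamma\setminus W}$ with $t\in\Z$. All other entries are zero.
\end{df}

Let $\cA_\omega$ be the move of type $\omega$ with coefficient $\one_{t=k}$.
Next, take non-empty sets $I\subseteq\Gamma_1\setminus\omega$ and $I'\subseteq\Gamma_2\setminus\omega$, and powers of two $Y,Y'\in[P/2,P^{2rM}]$.
Put $\Delta=\lfloor YY'/Q\rfloor$ and
\[ \kappa_\Delta(t)=\frac{\one_{1\le t\le\Delta}}{\Delta}\sum_{b/q}\e(-bt/q), \]
where $b/q$ runs over the reduced fractions modulo $1$ with $q\le Q$.
Let $\cC_{\omega,I,I',Y,Y'}$ be the move of type $\omega\cup I\cup I'$ with coefficient
\[ \one_{y\sim Y}\one_{y'\sim Y'}\,\kappa_\Delta(t-kyy'),\qquad\text{where } y=S_{I'}\text{ and }y'=S'_I. \]
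We call these moves \emph{spread}.
There are $Q^{o(1)}$ of them, and the coefficient of each satisfies
\begin{equation}\label{eq:spread}
|\kappa|\le\frac{Q^4}{X}\one_{|t|\le X},\qquad\text{where } X=5|k|YY'\ge P.
\end{equation}
Define
\[ \cA=M^{-r}\sum_\omega\cA_\omega,\qquad \cC=M^{-r}\sum_{\omega,I,I',Y,Y'}(-1)^{|I|+|I'|}\cC_{\omega,I,I',Y,Y'},\qquad \cE=\cA-\cC. \]

We first ignore the relation between $n$ and the labels.
Let $\phi$ and $\psi$ be finitely supported maps from the states to a Hilbert space, and put $\|\phi\|_0^2=\sum_s\|\phi(s)\|^2/S_\Gamma$.
To a move $\cK$ of type $W$ we attach the sum
\[ \sum_{s,s'}\frac{\cK(s,s')}{S_\Gamma S'_W}\langle\phi(s),\psi(s')\rangle. \]
Note that $S_\Gamma S'_W=S'_\Gamma S_W$ in each non-zero term.
Let $\cI(\phi,\psi)$ be the linear combination of these sums corresponding to $\cE$.

\begin{prop}\label{prop:ideal}
We have $|\cI(\phi,\psi)|\ll M^{-r/4}\|\phi\|_0\|\psi\|_0$.
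\end{prop}
\begin{proof}
We take Fourier transforms in $n$ and fix the frequency $\theta$.
After removing the common factor $V^{rM}$, we can assume that $\phi$ and $\psi$ are functions of a random list, with mean square $1$.
A move of type $W$ then contributes
\[ \E\sum_t\kappa(t,S,S')\,\e(t\theta S_{\Gamma\setminus W})\langle\phi(S),\psi(S')\rangle, \]
where $S'$ is obtained from $S$ by resampling the labels in $W$.

In this proof, $E_W$ denotes averaging over the labels in $W$.
The contribution of $\cA_\omega$ is $\E\,\e(k\theta S_{\Gamma\setminus\omega})\langle E_\omega\phi(S),E_\omega\psi(S)\rangle$.
Put $\Pi_i^\omega=\prod_{j\in\Gamma_i\setminus\omega}(1-E_{\{j\}})$.
As $\omega\cap\Gamma_i$ runs over its $M^{r/2}$ values, the projections $\Pi_i^\omega E_{\omega\cap\Gamma_i}$ are mutually orthogonal.
So the averages of $\|\Pi_1^\omega E_\omega\phi\|^2$ and $\|\Pi_2^\omega E_\omega\psi\|^2$ over $\omega$ are at most $M^{-r/2}$.
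With a total error of at most $2M^{-r/4}$, we can therefore apply $1-\Pi_1^\omega$ to $E_\omega\phi$ and $1-\Pi_2^\omega$ to $E_\omega\psi$.
Expanding both products replaces the contribution of $\cA_\omega$ by
\[ \sum_{I,I'\ne\emptyset}(-1)^{|I|+|I'|}\,\E\,\e(k\xi yy')\langle\phi(S),\psi(S')\rangle, \]
where $W=\omega\cup I\cup I'$, $\xi=\theta S_{\Gamma\setminus W}$, $y=S_{I'}$ and $y'=S'_I$.

Now subtract the contribution of $\cC$, and fix $\omega,I,I',Y,Y'$ and the labels outside $W$.
What remains is
\begin{equation}\label{eq:bilinear}
\big(1-\widehat\kappa(\xi)\big)\sum_{y\sim Y,\ y'\sim Y'}\e(k\xi yy')\langle\alpha_y,\beta_{y'}\rangle,\qquad \widehat\kappa(\xi)=\sum_t\kappa_\Delta(t)\e(t\xi),
\end{equation}
with $\alpha_y=E_W(\one_{S_{I'}=y}\phi)$ and $\beta_{y'}=E_W(\one_{S_I=y'}\psi)$.
Each value of $y$ has probability at most $Q^{o(1)}/Y$.
Hence $\sum_y\|\alpha_y\|^2\le Q^{o(1)}Y^{-1}E_W\|\phi\|^2$, and similarly for $\beta$.

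At most one of the fractions defining $\kappa_\Delta$ is at distance less than $1/(2Q^2)$ from $\xi$.
The others contribute at most $Q^4/\Delta$ to $\widehat\kappa(\xi)$.
In particular, $|\widehat\kappa|\le2$.
Choose a reduced fraction $b/q$ with $q\le YY'/Q^{1/2}$ and $|k\xi-b/q|\le Q^{1/2}/(qYY')$.
If $q\le Q^{1/2}$, then $\xi$ is within $Q^{1/2}/(YY')$ of a fraction with denominator at most $Q$, so $1-\widehat\kappa(\xi)\ll Q^{-1/2}$.
Otherwise, Vinogradov's bilinear estimate \cite[Ch.~13]{IK04} bounds the norm of the matrix $(\e(k\xi yy'))$ by
\[ Q^{o(1)}\Big(\frac{YY'}q+Y+Y'+q\Big)^{1/2}\le Q^{-1/4+o(1)}(YY')^{1/2}. \]
In both cases \eqref{eq:bilinear} is at most $Q^{-1/4+o(1)}(E_W\|\phi\|^2E_W\|\psi\|^2)^{1/2}$ in absolute value.
We conclude by averaging over the other labels and summing over the spread moves.
\end{proof}

\begin{df}
Given $z\in\Omega$, a state $(n,S)$ is \emph{admissible} if all its labels hit $n$ and at most $T$ other primes hit $n$.
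It is \emph{live} if it is admissible and $S$ is good.
\end{df}

For each $n$, there are at most $(T+rM)^{rM}=Q^{o(1)}$ admissible states $(n,S)$.
Bounding row and column sums with \eqref{eq:spread}, we see that
\begin{equation}\label{eq:schur}
\text{the matrix $\big(|\cE(s,s')|\big)$ has norm at most $Q^5$ on the admissible states.}
\end{equation}
For a finitely supported map $\Phi$ from the states to $L^2(\Omega)$, put
\[ \|\Phi\|^2=\sum_s\|\Phi(s)\|^2,\qquad \|\Phi\|_*^2=\|\Phi\|^2+\frac1B\sum_s\Inf(\Phi(s)). \]
The point of the next proof is that a state has $M^r$ neighbouring positions, far more than a function of degree $B$ can be sensitive to.

\begin{prop}\label{prop:step}
Assume that $\Phi(s)$ and $\Psi(s)$ vanish at every $z$ for which $s$ is not live.
Then, with $\eta=M^{-r/5}$, we have
\[ \Big|\sum_{s,s'}\cE(s,s')\langle\Phi(s),\Psi(s')\rangle\Big|\le\eta\|\Phi\|_*\|\Psi\|_*. \]
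\end{prop}
\begin{proof}
For $s=(n,S)$, let $\phi(s)$ be $\Phi(s)$ with $z_p$ set equal to $n$ for every label $p$.
Define $\psi$ in the same way from $\Psi$.
Only good lists occur, so
\[ \|\phi\|_0=\|\Phi\|,\qquad\sum_s\frac{\Inf(\phi(s))}{S_\Gamma}\le B\|\Phi\|_*^2, \]
and likewise for $\psi$.
By Proposition~\ref{prop:ideal}, it suffices to show that the sum in the statement differs from $\cI(\phi,\psi)$ by $O(M^{-r/4}\|\Phi\|_*\|\Psi\|_*)$.
We compare them move by move.
Write $s'=(n',S')$ and let $W$ be the type of the move.

We first discard the pairs with $\gcd(S_W,S'_W)>1$.
Resampling the labels in $W$ produces a common prime with probability $O(M^2/P)$.
So these pairs contribute at most $Q^5P^{-1}\|\Phi\|\|\Psi\|$ to $\cI$, by the Cauchy--Schwarz inequality.
In the sum in the statement, both states are live, so a common prime divides $n'-n$ and hence $t$.
This cannot happen for $t=k$.
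For a spread move, it leaves $O(MX/P)$ values of $t$ once either state is given.
The row and column sums then give the same bound.

For the other pairs, let $a$ and $b$ be the tuples of labels of $S$ and $S'$ in $W$.
Let $\phi(s)_b$ be $\phi(s)$ with the coordinates in $b$ set equal to $n'$.
Let $\psi(s')_a$ be $\psi(s')$ with the coordinates in $a$ set equal to $n$.
Then
\[ \langle\Phi(s),\Psi(s')\rangle=\frac{\langle\phi(s)_b,\psi(s')_a\rangle}{S_\Gamma S'_W}. \]
Let $\one_a$ and $\one_b$ indicate that at most $T$ primes outside both lists hit $n$ and $n'$, respectively.
The functions $\phi(s)$ and $\phi(s)_b$ vanish where $\one_a=0$, while $\psi(s')$ and $\psi(s')_a$ vanish where $\one_b=0$.
Put
\[ \delta=\|\one_b(\phi(s)_b-\phi(s))\|,\qquad\delta'=\|\one_a(\psi(s')_a-\psi(s'))\|. \]
It follows that
\begin{equation}\label{eq:diff}
\big|\langle\phi(s)_b,\psi(s')_a\rangle-\langle\phi(s),\psi(s')\rangle\big|\le\delta\delta'+\delta\|\psi(s')\|+\delta'\|\phi(s)\|.
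\end{equation}

Fix $s$ and sum over $s'$ with the weights $|\cK(s,s')|/S'_W$.
For $\cA$, the total weight is at most $1$, and the possible values of $n'$ are $n+kS_\Gamma/S_\omega$.
Since $S$ is good, at most $2^r$ of them lie in any class modulo a prime $p\in\cP$ which is not a label.
Moreover, $\phi(s)$ does not depend on the coordinates at the labels.
So Lemma~\ref{lem:pin} and \eqref{eq:proj} bound the weighted sum of $\delta^2$ by
\[ O\big((T+r)^r(M^{-r}+P^{-1})\big)\Inf(\phi(s))\le M^{-r/2}\,\frac{\Inf(\phi(s))}B, \]
where we used $B\ll M^{50}$ and $r\ge200$.
For a spread move, the total weight is at most $3Q^4$.
The positions $n+tS_{\Gamma\setminus W}$ with $|t|\le X$ meet each class modulo such a prime $p$ at most $3X/P$ times.
So the same argument, with \eqref{eq:spread}, bounds the weighted sum of $\delta^2$ by $Q^5P^{-1}\Inf(\phi(s))$.

The symmetric bounds hold for $\delta'$.
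Applying the Cauchy--Schwarz inequality to the three terms of \eqref{eq:diff}, we get a total error of $\big(O(M^{-r/4})+P^{-1/2+o(1)}\big)\|\Phi\|_*\|\Psi\|_*$.
\end{proof}

Let $\cE_z$ be the restriction of $\cE$ to the states $(n,S)$ with $1\le n\le H$ which are live in $z$, extended by zero.

\begin{thm}\label{thm:norm}
In any interval of at least $\exp(L^{9/10})$ integers, the proportion of $n_0$ with $\|\cE_{z(n_0)}\|>4\eta$ is at most $e^{-N}$.
\end{thm}
\begin{proof}
There are at most $H^2$ states with $1\le n\le H$, and the entries of $\cE$ are bounded by $H$.
Fix such a state $s_0$.
Let $\Psi_0$ be the unit vector at $s_0$, multiplied by the indicator that $s_0$ is live.
Define $\Psi_1,\ldots,\Psi_N$ by applying $\cE_z$ and $\cE_z^*$ alternately.
Each coordinate of $\Psi_j$ is a linear combination of indicators that $j+1$ given states are live.
The absolute values of the coefficients add up to at most $H^{3N}$.

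Put $a_j=\|\Psi_j\|^2+e^{-B}$.
Lemma~\ref{lem:trunc}.\ref{trunc:deg} and \eqref{eq:inf} give $\|\Psi_j\|_*^2\le2a_j$.
Now $\|\Psi_j\|^2$ is the inner product of $\Psi_j$ with $\cE_z\Psi_{j-1}$ or $\cE_z^*\Psi_{j-1}$.
Hence Proposition~\ref{prop:step} yields
\[ a_j\le2\eta\sqrt{a_ja_{j-1}}+e^{-B},\qquad\text{so that}\qquad a_j\le4\eta^2a_{j-1}+2e^{-B}. \]
As $a_0\le2$, we obtain $a_N\le3(2\eta)^{2N}$.
Summing over $s_0$ gives
\[ \E\Tr(\cE_z^*\cE_z)^N\le3H^2(2\eta)^{2N}. \]
The trace is a linear combination of indicators that $2N$ given states are live, with coefficients of total size $H^{O(N)}$.
By Lemma~\ref{lem:trunc}.\ref{trunc:int}, its mean over the points $z(n_0)$ is at most $4H^2(2\eta)^{2N}$.
So the proportion in the statement is at most $4H^24^{-N}\le e^{-N}$.
\end{proof}

\section{Correlations}\label{sec:corr}

We now apply Theorem~\ref{thm:norm} to an arithmetic function.
Fix $A\ge1$ and an even integer $r\ge500(3A+5)$.
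Let $0<|k|\le L^A$ and let $\chi$ be a Dirichlet character of modulus at most $L^A$.
Let $f$ be a function on the integers, supported in $[x^{1/A},x^A]$, such that $|f|\le L^A\tau$ and
\begin{equation}\label{eq:cancel}
\Big|\sum_{u\in I,\ u\equiv b\ (q)}\frac{f(u)}u\Big|\le x^{-1/A}
\end{equation}
for all intervals $I$ and all residue classes $b$ modulo $q$.
Writing $F=(\chi\one_\cP)^{*r}*f$, we define
\[ C(f)=\sum_t\frac{F(t)\overline{F(t+k)}}{\sqrt{t(t+k)}}. \]
Let $f^\circ$ be the restriction of $f$ to the integers divisible by at most $T$ primes of $\cP$.
For $0\le j\le rM$, put $F_j=(\chi\one_\cP)^{*j}*f^\circ$.
Note that $|F_j(v)|\le L^A(2\log v)^j\tau(v)\le Q^{o(1)}\tau(v)$.

\begin{lemma}\label{lem:fcirc}
We have $C(f)-C(f^\circ)\ll L^{-A-1}$.
Moreover, $f^\circ$ satisfies \eqref{eq:cancel} with right-hand side $\exp(-L^{4/5})$.
\end{lemma}
\begin{proof}
The functions $F$ and $F_r$ are bounded by $L^{O(1)}\tau$.
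They differ only on integers $t\le x^{A+1}$ with more than $T$ prime factors in $\cP$.
The sum of the reciprocals of these integers is $O(L/T!)$, which is smaller than every fixed power of $1/L$.
The first claim follows from the Cauchy--Schwarz inequality.

For the second, write $f^\circ(u)=f(u)\sum_{d\mid u}g(d)$.
Here $g$ is supported on squarefree products of primes of $\cP$, and $|g|\le\tau$.
By \eqref{eq:cancel}, the terms with $d\le x^{1/(2A)}$ contribute $O(Lx^{-1/(2A)})$.
Every larger $d$ has at least $L^{9/10}/(3A)$ prime factors.
So the other terms contribute at most $L^{O(1)}2^{-L^{9/10}/(3A)}\prod_{p\in\cP}(1+8/p)$.
\end{proof}

The next lemma is a simple instance of the method of \cite{MR16}.

\begin{lemma}\label{lem:blocks}
Let $1\le j\le rM$ and $q\le Q$. Put $h=P^{0.99}$ and $a(v)=F_j(v)\e(bv/q)/\sqrt v$, where $b\in\Z$.
The support of $a$ is covered by disjoint intervals of length at most $3h$, called blocks, such that every interval of length $y\ge h$ meets $O(y/h)$ blocks and
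\[ \sum_{I\text{ a block}}\Big|\sum_{v\in I}a(v)\Big|^2\ll P^{0.96}. \]
\end{lemma}
\begin{proof}
We cover the support by $O(L)$ disjoint intervals $(X,2X]$ and treat one of them.
Put $\lambda=h/X$.
For $v\le3X$, the number $a(v)$ is the coefficient of $v^{-it}$ in
\[ D(t)=\sum_{p\in\cP}\sum_{u\le3X/P}\frac{\chi(p)F_{j-1}(u)\e(bpu/q)}{(pu)^{1/2+it}}. \]
Expand $\e(bpu/q)=\sum_{\psi\bmod q}c_\psi(u)\psi(p)$, where $c_\psi$ has period $q$ and $|c_\psi|\le1$.
Then $D=\sum_\psi D_\psi D'_\psi$, with
\[ D_\psi(t)=\sum_{p\in\cP}\frac{\chi(p)\psi(p)}{p^{1/2+it}},\qquad D'_\psi(t)=\sum_{u\le3X/P}\frac{c_\psi(u)F_{j-1}(u)}{u^{1/2+it}}. \]
For $|t|\le P$, we fix the $j-1$ primes in $F_{j-1}$ and a class modulo $q$.
Lemma~\ref{lem:fcirc} and partial summation give $D'_\psi(t)\ll QPX^{1/2}\exp(-L^{4/5})$.
For $|t|>P$, Lemma~\ref{lem:analytic}.\ref{an:primes} gives $|D_\psi(t)|^2\ll P^{0.947}\log^4(x|t|)$, because $1.01\cdot15/16<0.947$.
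The mean value theorem \cite[Thm.~9.1]{IK04} shows that $\int_{-Z}^Z|D'_\psi|^2\le Q^{o(1)}Z$ for $Z\ge1/\lambda$.
Altogether,
\[ \int_{\mathbb R}|D(t)|^2\min(\lambda^2,t^{-2})\,dt\ll\lambda P^{0.95}. \]
By Plancherel's theorem, the same bound holds for $\int_X^{2X}\big|\sum_{w<v\le we^\lambda}a(v)\big|^2\,dw/w$.
So, for some $w_0\in[X,Xe^\lambda)$, the blocks $(w_0e^{i\lambda},w_0e^{(i+1)\lambda}]$ contained in $(X,2X]$ contribute $O(P^{0.95})$.
We take the two remaining pieces of $(X,2X]$ as blocks too. They contribute $O(1)$.
\end{proof}

\begin{thm}\label{thm:corr}
We have $C(f)\ll L^{-A}$.
\end{thm}
\begin{proof}
Define a function on the states by
\[ \Theta(n,S)=\chi(S_\Gamma)f^\circ(n/S_\Gamma)/\sqrt n \]
when $n$ is a positive multiple of $S_\Gamma$, and by zero otherwise.
It is supported on states which are admissible in $z(0)$, and $\|\Theta\|^2\ll V^{rM}L^{2A+4}$.
Write $\cK[\Theta]=\sum_{s,s'}\cK(s,s')\Theta(s)\overline{\Theta(s')}$.
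For a move of type $W$, we divide $n$ and $n'$ by $S_{\Gamma\setminus W}$.
The sum over the labels outside $W$ then gives a factor $V^{rM-|W|}$.
In particular,
\begin{equation}\label{eq:raw}
\cA[\Theta]=V^{rM-2r}C(f^\circ).
\end{equation}

In the same way, for a spread move $\cK$, the value $|\cK[\Theta]|$ is at most
\[ \frac{Q^{o(1)}}{\Delta}\sum_{b/q}\ \sum_{y\sim Y,\ y'\sim Y'}\frac1{\sqrt{yy'}}\sum_v\frac{|F_{r+|I|}(v)|}{\sqrt v}\Big|\sum_{v'\in J_v}a(v')\Big|. \]
Here $a(v')=F_{r+|I'|}(v')\e(by'v'/q)/\sqrt{v'}$, and $J_v$ is the interval $0<y'v'-yv-kyy'\le\Delta$.
These intervals have length at most $y$, and their endpoints advance in steps of $y/y'$.
Recall that $y\ge P/2$.
So each block of Lemma~\ref{lem:blocks} meets $O(y')$ of the intervals.
Each interval consists of $O(y/h)$ full blocks and at most two partial ones, apart from points where $a$ vanishes.
As $\sum|a|^2\le Q^{o(1)}$, we get
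\[ \sum_v\Big|\sum_{v'\in J_v}a(v')\Big|^2\ll y'\Big(\frac yhP^{0.96}+hQ^{o(1)}\Big)\le yy'P^{-0.01+o(1)}. \]
The Cauchy--Schwarz inequality in $v$ now gives
\begin{equation}\label{eq:comparison}
\cC[\Theta]\ll P^{-0.004}.
\end{equation}

It remains to bound $\cE[\Theta]$.
Let $\Theta'$ be the restriction of $\Theta$ to good lists.
By Lemma~\ref{lem:good}, we have $\|\Theta-\Theta'\|^2\le QP^{-1}\|\Theta\|^2$.
Let $\Theta_{n_0}$ be the restriction of $\Theta'$ to $n_0<n\le n_0+H$.
Every non-zero entry of $\cE$ has $|n-n'|\le H^{o(1)}$, and its two states lie together in $H-|n-n'|$ of these windows.
So \eqref{eq:schur} gives
\[ \cE[\Theta]=\frac1H\sum_{n_0}\cE[\Theta_{n_0}]+O(P^{-1/3}\|\Theta\|^2). \]
After a translation, the matrix acting on $\Theta_{n_0}$ is $\cE_{z(n_0)}$.
The windows where its norm is at most $4\eta$ contribute at most $4\eta\|\Theta\|^2$.

Let $\rho(n)$ be the proportion of the other windows among those containing $n$.
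By Theorem~\ref{thm:norm}, we have $\sum_n\rho(n)/n\ll Le^{-N}$, where $x^{1/A}\le n\le x^{A+1}$.
By \eqref{eq:schur} and the Cauchy--Schwarz inequality, these windows contribute at most
\[ Q^6\sum_n\frac{\rho(n)\tau(n)^2}n\le e^{-N/3}. \]
Combining this with \eqref{eq:raw} and \eqref{eq:comparison}, and using $V^{-rM}=Q^{o(1)}$, we obtain $C(f^\circ)\ll\eta L^{2A+4}\ll L^{-A}$.
We conclude by Lemma~\ref{lem:fcirc}.
\end{proof}

\section{Shifted primes}\label{sec:shifted}

Fix $\sigma=\pm1$, a positive even integer $c$, and integers $m_0\ge1$ and $h_0$ with
\begin{equation}\label{eq:local}
\gcd\big(h_0(ch_0+\sigma),m_0\big)=1.
\end{equation}
In this section, we show that $ch+\sigma$ is often prime when $h\equiv h_0\pmod{m_0}$ is a suitable random product of primes.
We take $A=5000$ and fix $r$ as in Section~\ref{sec:corr}.

Put $y_1=\dots=y_{100}=x$ and $y_{i+1}=y_i^{3/4}$ for $i\ge100$.
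Let $J$ be the last index with $y_J\ge L^{20}$.
Then $J\le4\log L$ and $y_J<L^{80/3}$.
Choose independently primes $p_i\in(y_i,y_i^2]$ for $1\le i\le J$, and $r$ further primes in $\cP$, in each case with probability proportional to $1/p$.
Let $h$ be their product, so that $x^{100}<h<x^{207}$.

A prime lies in at most three of the intervals $(y_i,y_i^2]$ with $i\ge100$.
So each value of $h$ arises from at most $100!\,3^J(J+r)^r$ choices.
The normalizing factor is at most $2^JV^{-r}$.
Hence
\begin{equation}\label{eq:law}
\Pr(h=n)\le L^{10}/n.
\end{equation}
The same bound holds for the product of any fixed subfamily of the chosen primes.
We write $\E'$ for the expectation with the additional factor $\one_{h\equiv h_0\,(m_0)}$.

Put $x_0=x^{1/100}$.
For $n>x_0$, Vaughan's identity \cite[Prop.~13.4]{IK04} reads $\Lambda(n)=\Lambda_1(n)+\Lambda_2(n)$, where
\[ \Lambda_1(n)=\sum_{\substack{d\mid n\\ d\le x_0}}\mu(d)\log\frac nd-\sum_{\substack{dd'\mid n\\ d,d'\le x_0}}\mu(d)\Lambda(d'),\qquad \Lambda_2(n)=\sum_{\substack{m\mid n\\ m>x_0}}\mu(m)\beta(n/m). \]
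Here $0\le\beta(n)\le\log n$, and $\beta(n)=0$ for $n\le x_0$.

\begin{lemma}\label{lem:typeI}
As $x\to\infty$, the quantity $\E'\Lambda_1(ch+\sigma)$ tends to a positive limit.
\end{lemma}
\begin{proof}
Put $g(d)=1/\varphi(d)$ if $\gcd(d,cm_0)=1$, and $g(d)=0$ otherwise.
For $d\le x_0^2$ and $j\in\{0,1\}$, we claim that
\[ \E'\big(\one_{d\mid ch+\sigma}\log^jh\big)=\frac{g(d)}{\varphi(m_0)}\big(1+O(L^{-15})\big)\E\log^jh+O(x^{-1/40}). \]
If $g(d)=0$, then the left-hand side vanishes by \eqref{eq:local}.
Otherwise, the conditions put $h$ in a reduced class modulo $dm_0$, which we detect with characters.
The principal character gives the main term, since $\gcd(h,dm_0)>1$ has probability $O(L^{-18})$.
For any other character $\chi$, Lemma~\ref{lem:analytic}.\ref{an:primes} gives $\E\chi(p_1)=\E\chi(p_2)\ll x^{-1/32}L^2$.
When $\log h$ is written as the sum of the logarithms of the chosen primes, each term keeps at least one of these two factors.
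This proves the claim.

The series $\sum_d\mu(d)g(d)d^{-s}$ equals $G(s)/\zeta(1+s)$, where $G$ converges absolutely for $\Re s\ge-1/4$.
As $c$ is even, we have $G(0)=\prod_p(1-g(p))(1-1/p)^{-1}>0$.
For a prime power $d'$ with $g(d')\ne0$, replacing $g(d)$ by $g(dd')/g(d')$ only removes one Euler factor of $G$.
So the prime number theorem gives
\[ -\sum_{d\le x_0}\mu(d)g(d)\log d=G(0)+o(1),\qquad\sum_{d\le x_0}\mu(d)g(dd')\ll\frac{L^{-10}}{\varphi(d')}, \]
uniformly for $d'$ equal to $1$ or a prime power.
Since $\log(ch+\sigma)=\log c+\log h+O(x^{-100})$, the limit is $G(0)/\varphi(m_0)$.
\end{proof}

\begin{lemma}\label{lem:typeII}
We have $\E'\Lambda_2(ch+\sigma)=o(1)$.
\end{lemma}
\begin{proof}
Write $ch+\sigma=mn$.
We restrict $m$ to one of $O(L)$ intervals $(X,2X]$ with $x_0\le X\le x^{208}$, and to a class modulo $cm_0$.
Let $\alpha$ be the resulting restriction of $\mu$.
The congruence on $h$ is equivalent to $mn\equiv ch_0+\sigma\pmod{cm_0}$, so it can now be absorbed in $\beta(n)$.

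We next extract from $h$ a divisor close to $Z_0=XL^{-100}$.
Go through $i=1,\ldots,J$ in order, and accept $p_i$ if the product of the previously accepted primes is at most $Z_0/y_i^2$.
The product $d_0$ of all accepted primes is at most $Z_0$.
If every $p_i$ is accepted, then $ch+\sigma<Xx_0$ and there is no contribution.
Otherwise, let $i$ be the last rejected index.
Then $\prod_{i<j\le J}y_j<y_i^2$.
As $\sum_{j=1}^4(3/4)^j>2$, we get $i\ge J-3$.
Hence $d_0>Z_0/y_i^2\ge Z_0L^{-127}$.

The event that a given set of indices is the accepted one depends only on the primes with these indices.
So we can fix this set without changing the law of the other primes.
We also fix a range $Z<d\le2Z$ for $d=cd_0$, where $XL^{-228}\le Z\ll XL^{-100}$.
In this way we obtain $O(L^5)$ sums of the form
\[ \Sigma=\sum_{mn-dv=\sigma}\frac{\alpha(m)\beta(n)\gamma(d)a(v)}{dv}. \]
Here $v=h/d_0$ and $a=\one_\cP^{*r}*a_0$.
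By \eqref{eq:law}, the functions $\gamma$, $a$ and $a_0$ are $O(L^{10})$.
All variables are at most $x^{209}$.
It suffices to show that $\Sigma\ll L^{-6}$.

With a negligible error, we replace $dv$ in the denominator by $\sqrt{dvmn}$.
Let $w\ge0$ be a smooth function supported in $[1/2,3]$, with $w\ge1$ on $[1,2]$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cauchy}
|\Sigma|^2\ll L^{23}\sum_dw(d/Z)\sum_{n\in\Z}\Big|\sum_{m,v:\ mn-dv=\sigma}\frac{\alpha(m)a(v)}{\sqrt{mv}}\Big|^2.
\end{equation}
As $\gcd(d,n)=1$, any two solutions $(m,v)$ and $(m',v')$ satisfy $m'=m+kd$ and $v'=v+kn$ for an integer $k$, and $|k|\le2L^{228}$.
The terms with $k=0$ contribute to the right-hand side of \eqref{eq:cauchy}
\[ \ll L^{43}\frac ZX\sum_{1<t\le x^{420}}\frac{\tau(t)\tau(t+\sigma)}t\ll L^{-53}. \]
For a given $k\ne0$, we can eliminate $d$ and $n$.
The corresponding terms add up to
\[ \sum_{\substack{mv'-m'v=\sigma k\\ m\equiv m',\ v\equiv v'\ (k)}}w\Big(\frac{m'-m}{kZ}\Big)\frac{\alpha(m)\alpha(m')a(v)a(v')}{\sqrt{m'v\cdot mv'}}. \]
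Write $w(t)=\int\widehat w(\xi)\e(\xi t)\,d\xi$ and fix the common class $m_1$ of $m$ and $m'$ modulo $k$.
For the other congruence we use
\[ \one_{v\equiv v'\,(k)}=\sum_{k_0\mid k}\frac1{\varphi(|k|/k_0)}\sum_{\chi\bmod|k|/k_0}\chi(v/k_0)\overline{\chi(v'/k_0)}, \]
where $k_0>0$ and $\chi$ vanishes on non-integers.
The primes of $\cP$ do not divide $k$.
So the remaining sum is the correlation $C(f)$, with shift $\sigma k$, of
\[ f(u)=\sum_{mv=u,\ m\equiv m_1\,(k)}\alpha(m)\,\e\Big(\frac{\xi m}{kZ}\Big)\chi(v/k_0)a_0(v). \]
This function has the support and size required in Section~\ref{sec:corr}.
To check \eqref{eq:cancel}, we fix $v$ and apply Lemma~\ref{lem:analytic}.\ref{an:mobius} with partial summation in $m$.
The result is $O\big(L^{11}X^{-1/40}(1+|\xi|X/Z)\big)$, which is at most $x^{-1/5000}$ for $|\xi|\le P$.
For these $\xi$, Theorem~\ref{thm:corr} gives $C(f)\ll L^{-5000}$.
For the others, we use $C(f)\ll L^{O(1)}$ and $\int_{|\xi|>P}|\widehat w|\ll1/P$.
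There are $O(L^{684})$ triples $(k,m_1,k_0)$.
Therefore $|\Sigma|^2\ll L^{-53}$.
\end{proof}

\begin{thm}\label{thm:shifted}
Consider the primes $\ell=ch+\sigma$ in $[x^{100},x^{210}]$ such that $h\equiv h_0\pmod{m_0}$ and all prime factors of $h$ lie in $(L^{20},x^2]$.
The sum of their reciprocals is $\gg L^{-11}$.
\end{thm}
\begin{proof}
By Lemmas~\ref{lem:typeI} and~\ref{lem:typeII}, we have $\E'\Lambda(ch+\sigma)\gg1$.
By \eqref{eq:law}, the proper prime powers contribute $o(1)$, and each prime $\ell$ contributes $O(L^{11}/\ell)$.
\end{proof}

\section{Inert primes and principal genera}\label{sec:genus}

We return to a real quadratic field $K$ and complete the proof of the Main Theorem.

\begin{prop}\label{prop:unit}
Let $\sigma$, $c$, $m_0$ and $h_0$ be as in Section~\ref{sec:shifted}.
Assume that $d_K\mid m_0$ and $\chi_K(ch_0+\sigma)=\sigma$.
Then, for every $b\ge1$, there are infinitely many primes $\ell=ch+\sigma$ such that $\chi_K(\ell)=\sigma$ and $h$ is coprime to $b\cdot i_K(\ell)$.
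\end{prop}
\begin{proof}
The primes in Theorem~\ref{thm:shifted} satisfy $\chi_K(\ell)=\sigma$, and $\gcd(h,b)=1$ when $x$ is large.
Consider those for which a prime $q\in(L^{20},x^2]$ divides $i_K(\ell)$.
By Lemma~\ref{lem:kummer} and partial summation, the sum of their reciprocals is
\[ \ll\sum_{L^{20}<q\le x^2}\big(q^{-2}+x^{-100/32}L\big)\ll L^{-20}. \]
This is $o(L^{-11})$, so some primes remain for every large $x$.
\end{proof}

\begin{thm}\label{thm:inert}
There are infinitely many inert primes $\ell$ with $\Pic(R_\ell)\simeq\Pic(\cO)$ if and only if $\eps$ has norm $-1$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:pic}, for odd $\ell$ the isomorphism amounts to $i_K(\ell)=1$, which forces $\eps$ to have norm $-1$.
Assume that this is the case.
Then every odd prime $p\mid d_K$ is $1$ modulo $4$.
Choose $u\equiv3\pmod8$ with $\chi_K(u)=-1$ and $u\not\equiv-1\pmod p$ for all such $p$.
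If $d_K=8$, we can take $u=3$.
Otherwise $u$ exists because, modulo each $p$, both the residue $1$ and the non-residues are allowed.

Apply Proposition~\ref{prop:unit} with $\sigma=-1$, $c=4$, $m_0=2d_K$ and $h_0=(u+1)/4$.
We get infinitely many inert primes $\ell=4h-1$ whose index is coprime to $h$.
The index divides $4h$, and it is odd by Lemma~\ref{lem:pic}.\ref{pic:odd}. Hence it equals $1$.
\end{proof}

\begin{thm}\label{thm:genus}
For all but at most $1024$ fields $K\in\cF$, every finite abelian group is isomorphic to the principal genus of infinitely many orders in $K$.
\end{thm}
\begin{proof}
Let $K=\Q(\sqrt d)$ have the property in Corollary~\ref{cor:anchor}.
Let $G=\prod_{j=1}^t\Z/n_j\Z$ and write $|G|=2^am$ with $m$ odd.
We choose distinct primes $\ell_0,\ldots,\ell_{t+1}$ as follows.
\begin{itemize}
\item The prime $\ell_0\equiv1\pmod m$ is split and $i_K(\ell_0)=1$.
\item For $1\le j\le t$, the prime $\ell_j=2n_jh_j+1$ is split.
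\item The prime $\ell_{t+1}=2^{a+2}h_{t+1}-1$ is inert.
\item For $1\le j\le t+1$, the integer $h_j$ is coprime to $i_K(\ell_j)$, to $\ell_0-1$ and to $h_1\cdots h_{j-1}$.
\end{itemize}
The primes $\ell_1,\ldots,\ell_{t+1}$ come from Proposition~\ref{prop:unit} with $m_0=d$.
In the split case, take $h_0=1$ if $d\mid c$, and $ch_0\equiv3\pmod d$ otherwise.
In the inert case, let $ch_0-1$ be a non-residue modulo $d$.
Then $d\nmid h_0$, since $-1$ is a residue.

Put $C_j=U_{\ell_j}^2$.
By Lemma~\ref{lem:pic}.\ref{pic:odd}, the cyclic group $C_0$ has odd order.
This order is divisible by $m$, and $\eps^2$ generates $C_0$.
By the same lemma, $i_K(\ell_{t+1})=1$.
So $\eps^2$ also generates $C_{t+1}$, which has order $2^{a+1}h_{t+1}$.
For $1\le j\le t$, the group $C_j$ has order $n_jh_j$, and $\langle\eps^2\rangle$ contains its subgroup of order $h_j$.

Fix a prime $p$ and pass to $p$-parts.
We single out one factor $C$ of $\prod_jC_j$.
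Take $C_{t+1}$ if $p=2$, take $C_j$ if $p\mid h_j$ for some $j\ge1$, and take $C_0$ in all other cases.
Then $\eps^2$ generates $C$, the product $C'$ of the other factors is isomorphic to the $p$-part of $G$, and $|C|$ annihilates $C'$.
Hence $C\times C'=\langle\eps^2\rangle\times C'$.

It follows that $\big(\prod_jC_j\big)/\langle\eps^2\rangle\simeq G$.
By Lemma~\ref{lem:pic}.\ref{pic:genus}, this is the principal genus of $R_f$ for $f=\ell_0\cdots\ell_{t+1}$.
There are infinitely many choices for $\ell_{t+1}$.
\end{proof}

\section{Examples and applications}\label{sec:app}

\begin{example}\label{ex:five}
Let $K=\Q(\sqrt5)$ and denote the Fibonacci numbers by $u_n$.
Since $\eps^n=u_n\eps+u_{n-1}$, the order of $\eps$ in $U_\ell$ is the least $n\ge1$ with $\ell\mid u_n$.
For $\ell=11$, $31$ and $47$, this order is $10$, $30$ and $16$, respectively.
So $\Pic(R_{47})\simeq\Z/3\Z$.
The order $R_{11\cdot31}$ has class group $\Z/10\Z$ and principal genus $\Z/5\Z$.
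\end{example}

\begin{remark}
Theorem~\ref{thm:genus} shows in particular that every abelian group of odd order is the odd part of the class group of a real quadratic order.
The theorem would be false with the whole class group in place of the principal genus.
Indeed, let $K\in\cF$.
Each prime power exactly dividing $f$ contributes a cyclic factor to the $5$-part of $(\cO/f\cO)^\times/(\Z/f\Z)^\times$, and powers of $2$ contribute nothing.
So, if $\Pic(R_f)$ has $5$-rank at least $3$, then $f$ has at least two odd unramified prime factors.
In that case $\Pic(R_f)$ has even order.
Hence $(\Z/5\Z)^3$ is not the class group of an order in $K$.
\end{remark}

\subsection*{Half-factorial orders}
An order is \emph{half-factorial} if any two factorizations of an element into irreducibles have the same length.
By \cite{Car60}, the maximal order has this property if and only if its class number is at most $2$.
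By \cite{HK83} and \cite{Coy01}, the order $R_f$ with $f>1$ is half-factorial if and only if $\cO$ is half-factorial, $\cO=R_f\cdot\cO^\times$, and $f$ is a prime or twice an odd prime.

\begin{cor}
A real quadratic field contains infinitely many half-factorial orders if and only if its class number is at most $2$ and its fundamental unit has norm $-1$.
In particular, this holds for $\Q(\sqrt2)$.
\end{cor}
\begin{proof}
If $\ell$ is inert, then each element of $\cO$ lies in $\ell\cO$ or is invertible modulo $\ell$.
So $i_K(\ell)=1$ implies $\cO=R_\ell\cdot\cO^\times$, and the conditions are sufficient by Theorem~\ref{thm:inert}.
Conversely, if there are infinitely many half-factorial orders, then $\cO$ is half-factorial and one of the conductors $f$ has a prime factor $\ell\nmid2d_K$.
The equality $\cO=R_f\cdot\cO^\times$ gives $i_K(\ell)=1$.
Hence $\eps$ has norm $-1$ by Lemma~\ref{lem:pic}.\ref{pic:odd}.
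\end{proof}

\subsection*{Fibonacci numbers}
We keep the notation of Example~\ref{ex:five}.

\begin{cor}
There are infinitely many primes $\ell$ such that $u_{\ell+1}$ is the first positive Fibonacci number divisible by $\ell$, and such that the Fibonacci sequence has period $2(\ell+1)$ modulo $\ell$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:inert}, the unit $\eps$ has order $\ell+1$ in $U_\ell$ for infinitely many inert primes $\ell$.
The period is the order of $\eps$ in $(\cO/\ell\cO)^\times$.
It equals $2(\ell+1)$ because $\eps^{\ell+1}\equiv\eps\eps'=-1\pmod\ell$.
\end{proof}

\end{document}
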